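# Hyperscaling for the renormalised coupling of the three-dimensional Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the renormalised coupling $g(R)$ of the critical nearest-neighbour Ising model on $\mathbb Z^3$, that is, three minus the kurtosis of the magnetisation in a box of radius $R$. Hyperscaling predicts that $g(R)$ does not decay like a power of $R$. We prove this prediction, assuming only a weak growth condition on the susceptibility which holds whenever the exponent $\eta$ exists. The main tool is a correlation inequality that cuts one leg of the four-point Ursell function into two shorter legs. We apply the result to the first Lee–Yang zero and, under a near-critical hypothesis on the two-point function, to the relation $d\nu=2\Delta_4-\gamma$.

## 1. Introduction

Hyperscaling relations are the identities between critical exponents in which the dimension appears. For the Ising model they express that the connected four-point function is as large as the two-point function allows, up to factors smaller than any power. One inequality is classical [12]. The reverse inequality holds in dimension two [1] and fails above dimension four [1, 11]. Dimension three has been a long-standing question. Series expansions once suggested a small violation [5], and this prompted numerical tests based on the kurtosis of the magnetisation [6].

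We consider this kurtosis in the infinite-volume critical state. Let $M_R$ be the sum of the spins in a box of radius $R$, and set
$$
g(R)=3-\frac{\langle M_R^4\rangle}{\langle M_R^2\rangle^2}\in(0,2].
$$
If $g(R)=R^{-\omega^*+o(1)}$, then $\omega^*\ge0$ is called the hyperscaling violation exponent. Our main result (Theorem 2.3) shows that on $\mathbb Z^3$, if $\eta$ exists, then
$$
\limsup_{R\to\infty}\frac{\log g(R)}{\log R}=0. \tag{1.1}
$$
Thus $\omega^*$, if it exists, is zero. We do not prove the stronger conjecture that $g(R)$ stays bounded away from zero.

In the random current representation, $g(R)$ measures how likely two paths of size $R$ are to be connected. Suppose that this probability is polynomially small at all scales. We show that two paths started at distance $\ell$ then avoid each other up to distance $L$, even when $L$ is a very large power of $\ell$. Such paths can be joined at a cost polynomial in $\ell$, so a single current must visit many sites. In dimension three this forces two independent currents to meet too often, which is a contradiction.

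Much more is known about upper bounds on the coupling. We refer to Aizenman [1], Fröhlich [11], Aizenman and Graham [4], and Aizenman and Duminil-Copin [2], who proved that $g(R)\to0$ when $d=4$. The closest lower bound we know is due to Aizenman and Fernández [3]. It loses a power of the bubble diagram, which is expected to be a power of the length scale when $d=3$. Duminil-Copin and Panis [8] proved that the critical bubble diverges for $d=3,4$, and their theorem is our only input specific to these dimensions.

Several techniques below are borrowed. The averaging over many scales in Lemma 4.1 comes from the proof of the mixing theorem in [2], and (4.5) is Proposition A.3 of that paper. Inequality (4.6) is a reversed Simon–Lieb inequality; others, with diagrammatic error terms, are used in high dimensions in [9]. The joining argument in Step 4 is close to the Aizenman–Graham inequality [4] and to Cerf's treatment of two-arm events in percolation [7].

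The paper is organised as follows. Section 2 describes the model, lists the known results that we use and states the main theorem. Section 3 applies it to Lee–Yang zeros and to the thermodynamic form of hyperscaling. Section 4 contains the proof of Theorem 2.3.

## 2. Main results

### 2.1. Description of the model

Let $d\ge3$. We write $|x|$ for the supremum norm on $\mathbb Z^d$, $\Lambda_r=\{x:|x|\le r\}$, and $\mathbf 1_r$ for the indicator function of $\Lambda_r$. Radii are positive integers, and real radii are rounded down.

The Ising model on a finite graph $D$ gives $\sigma\in\{-1,1\}^D$ a probability proportional to $\exp(\beta\sum_{\{x,y\}}\sigma_x\sigma_y)$, where the sum is over the edges of $D$. We denote its two-point function by $G_D(x,y)$, with the convention that it vanishes unless $x,y\in D$. A set of vertices is identified with the graph that it induces. Except in Section 3.2, $\beta$ is the critical value $\beta_c$ of $\mathbb Z^d$.

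Let $\langle\cdot\rangle$ be the limit of the models on $\Lambda_N$ as $N\to\infty$, let $G(x,y)=\langle\sigma_x\sigma_y\rangle$, and set
$$
K(x,y,z,t)=\tfrac12\big[G(x,y)G(z,t)+G(x,z)G(y,t)+G(x,t)G(y,z)-\langle\sigma_x\sigma_y\sigma_z\sigma_t\rangle\big].
$$
Thus $-2K$ is the Ursell function. The function $K$ is symmetric, and by [1] (see (4.3) below)
$$
0\le K(x,y,z,t)\le G(x,y)G(z,t). \tag{2.1}
$$
We extend all kernels multilinearly to finitely supported functions, and write $Gf(v)=\sum_xG(v,x)f(x)$. With $M_R=\sum_{x\in\Lambda_R}\sigma_x$ and $\Sigma(R)=\langle M_R^2\rangle$, we have
$$
g(R)=\frac{2K(\mathbf 1_R,\mathbf 1_R,\mathbf 1_R,\mathbf 1_R)}{\Sigma(R)^2}.
$$
We also define
$$
\chi(R)=\sum_{x\in\Lambda_R}G(0,x),\qquad B(R)=\sum_{x\in\Lambda_R}G(0,x)^2,\qquad \Theta(R)=\frac{\chi(R)^2}{|\Lambda_R|\,B(R)}.
$$
Note that $\Theta\le1$ by the Cauchy–Schwarz inequality, and that
$$
|\Lambda_{R/2}|\,\chi(R/2)\le\Sigma(R)\le|\Lambda_R|\,\chi(2R). \tag{2.2}
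$$

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line. We use the following known results.

**(F1)** *Griffiths' inequalities.* Spin correlations are nonnegative and increase with the graph and with $\beta$. Moreover, $G_D(x,y)\ge G_D(x,v)G_D(v,y)$.

**(F2)** *Messager–Miracle-Solé inequalities* [16]. We have $G(0,x)\le G(0,|x|e_1)$, and $G(0,x)\le G(0,y)$ whenever $|x|\ge d|y|$. These hold for all $\beta\le\beta_c$.

**(F3)** *Sliding-scale infrared bound* [2, Theorem 5.6]. For $r\le R$, we have $\chi(R)/R^2\le C\chi(r)/r^2$.

**(F4)** *Simon–Lieb inequality* [10, 15, 18]. If $D$ is a set of vertices of a finite graph $H$, with $y\in D$ and $u\notin D$, then
$$
G_H(y,u)\le\beta\sum_{a\in D,\ b\notin D,\ a\sim b\text{ in }H}G_D(y,a)\,G_H(b,u).
$$
At $\beta_c$, we also have $\beta_c\sum_{a\in\Lambda_n,\,b\notin\Lambda_n,\,a\sim b}G_{\Lambda_n}(0,a)\ge1$ for every $n$. In particular, $\chi(R)\ge cR$.

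**(F5)** *Divergence of the bubble* [8]. If $d\in\{3,4\}$, then $B(R)\to\infty$.

To deduce (1.1) from our finite-scale estimate, we need to exclude very long plateaux of $\chi$.

**Assumption 1.** For every $\delta>0$, $\chi(R^{1+\delta})/\chi(R)\to\infty$ as $R\to\infty$.

*Remark 2.1.* We say that $\eta$ exists if $\chi(R)=R^{2-\eta+o(1)}$. This is implied by the usual definition $G(0,x)=|x|^{2-d-\eta+o(1)}$. By (F3) and (F4) we then have $0\le\eta\le1$, so Assumption 1 holds.

*Remark 2.2.* When $d=4$, it is shown in [8] that $\eta$ exists and equals $0$, so Assumption 1 is known. When $d=3$, we do not prove it.

### 2.2. Lower bounds for the renormalised coupling

The first part of the theorem is an unconditional estimate involving finitely many scales. The second part is the hyperscaling statement.

**Theorem 2.3.**

*(i) Let $d\ge3$ and $J\ge1$. There are $M,c_J>0$, depending only on $d$ and $J$, with the following property. Let $r_0\le\dots\le r_J$ satisfy $\chi(r_j)\ge M\chi(r_{j-1})$ for $1\le j\le J$, and put $r_{-1}=r_0$. Then either*
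$$
g(3r_j)\ge c_J\,(r_{j-2}/r_j)^{3d}\quad\text{for some }1\le j\le J, \tag{2.3}
$$
*or*
$$
g(3r_J)\ge c_J\,r_0^{-8d^2}\,\Theta(r_J). \tag{2.4}
$$

*(ii) Let $d\in\{3,4\}$. Under Assumption 1,*
$$
\limsup_{R\to\infty}\frac{\log g(R)}{\log R}=0.
$$
*If $\eta$ exists, then for every $\varepsilon>0$ there is $\theta>0$ such that, for every large $L$, some $R\in[L^\theta,3L]$ satisfies $g(R)\ge R^{-\varepsilon}$.*

The proof is in Section 4. We first comment on the role of the dimension.

*Remark 2.4.* For every $d\ge3$, the proof shows that Assumption 1 and polynomial decay of $g$ together imply that the bubble is finite. This is what happens when $d\ge5$. When $d=4$, the theorem shows unconditionally that the logarithmic decay proved in [2] cannot be improved to a power. The case $d=4$ also shows that (1.1) alone does not imply a non-Gaussian scaling limit.

## 3. Applications

Throughout this section, $d\in\{3,4\}$ and we assume that $\eta$ exists. By (2.2), $\Sigma(R)=R^{d+2-\eta+o(1)}$.

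### 3.1. The first Lee–Yang zero

Let $h(R)$ be the smallest positive zero of $s\mapsto\langle e^{isM_R}\rangle$. Its rate of decay defines the magnetic exponent $y_h$.

**Corollary 3.1.** *If $h(R)=R^{-y_h+o(1)}$, then $y_h=(d+2-\eta)/2$.*

*Proof.* By the Lee–Yang theorem [14] and Hadamard's factorisation, as in [17],
$$
\langle e^{zM_R}\rangle=\prod_{j\ge1}(1+z^2/h_j^2),\qquad h(R)=h_1\le h_2\le\cdots.
$$
Expanding the logarithm gives $\Sigma(R)=2\sum_jh_j^{-2}$ and $g(R)\Sigma(R)^2=12\sum_jh_j^{-4}$. Hence
$$
2\le h(R)^2\,\Sigma(R)\le 6/g(R),
$$
and Theorem 2.3(ii) gives the result. ∎

### 3.2. The relation $d\nu=2\Delta_4-\gamma$

We use a subscript $\beta$ for quantities at $\beta<\beta_c$, and put $\tau=\beta_c-\beta$. Set
$$
\chi_\beta=\sum_xG_\beta(0,x),\qquad U_\beta=2\sum_{x,y,z}K_\beta(0,x,y,z),\qquad \xi_\beta^{-1}=-\lim_{n\to\infty}\tfrac1n\log G_\beta(0,ne_1).
$$
The exponents are defined, as $\tau\to0$, by
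$$
\chi_\beta=\tau^{-\gamma+o(1)},\qquad \xi_\beta=\tau^{-\nu+o(1)},\qquad U_\beta=\tau^{-\gamma-2\Delta_4+o(1)}.
$$
To move away from $\beta_c$, we assume that the two-point function looks critical well below the correlation length. This is part of the usual scaling hypothesis, and it does not involve the four-point function.

**Assumption 2.** For every $\delta>0$ there is $a>0$ such that, for all large $R$, we have $\Sigma_\beta(R)\ge(1-R^{-a})\Sigma(R)$ whenever $\xi_\beta\ge R^{1+\delta}$.

**Corollary 3.2.** *Suppose that Assumption 2 holds and that $\gamma$, $\nu>0$ and $\Delta_4$ exist. Then $d\nu=2\Delta_4-\gamma$.*

*Proof.* Let $g_\beta=U_\beta/(\chi_\beta^2\xi_\beta^d)$, so that $g_\beta=\tau^{\lambda+o(1)}$ with $\lambda=d\nu+\gamma-2\Delta_4$. We must show that $\lambda=0$.

By (F1) and (F2), $G_\beta(0,x)\le e^{-|x|/\xi_\beta}$. Fix $\kappa>0$ and let $r=\xi_\beta^{1+\kappa}$. Inequality (2.1) holds at every $\beta$, so the terms of $\chi_\beta$ and $U_\beta$ with a point outside $\Lambda_r$ sum to $o(1)$. It follows that
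$$
\chi_\beta\le\chi(r)+o(1),\qquad U_\beta\le2|\Lambda_r|\chi_\beta^2+o(1).
$$
Since $\kappa$ is arbitrary, $\chi_\beta\le\xi_\beta^{2-\eta+o(1)}$ and $\lambda\ge0$.

Now fix $\delta>0$, take $a$ from Assumption 2, and let $0<\varepsilon<\min(a,\delta)$. Let $R\to\infty$ along radii with $g(R)\ge R^{-\varepsilon}$, and choose $\tau=R^{-(1+2\delta)/\nu}$. Then $\xi_\beta=R^{1+2\delta+o(1)}$. By (F1), $\langle M_R^4\rangle_\beta\le\langle M_R^4\rangle$, so
$$
|\Lambda_R|\,U_\beta\ge3\Sigma_\beta(R)^2-\langle M_R^4\rangle_\beta\ge\big(g(R)-6R^{-a}\big)\Sigma(R)^2\ge\tfrac12R^{-\varepsilon}\Sigma(R)^2.
$$
Therefore
$$
g_\beta\ge R^{-\varepsilon-o(1)}(R/\xi_\beta)^{d+4-2\eta}\ge R^{-17\delta-o(1)}.
$$
This gives $\lambda\le17\delta\nu$, and $\delta$ is arbitrary. ∎

## 4. Proof of Theorem 2.3

The proof has six steps. The central quantity is
$$
A(x,y;z,t)=G(x,y)G(z,t)-K(x,y,z,t)\ge0,
$$
the weight with which a path from $x$ to $y$ avoids a path from $z$ to $t$. Steps 1 and 2 establish the cutting inequality, whose error term is
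$$
\mathcal E(f,\alpha,h)=G(f,h)-2G(\alpha Gf,h)+2G(\alpha Gf,\alpha Gh).
$$
Here $\alpha Gf$ is the pointwise product of $\alpha$ and $Gf$. Step 3 iterates this inequality to bound $A$ from below. Steps 4 and 5 turn that bound into a lower bound on $g$, and Step 6 deduces part (ii).

We put $\phi_r=\mathbf 1_r/|\Lambda_r|$ and $\bar G(r)=\chi(r)/|\Lambda_r|$. The following lemma contains the two-point estimates that we need. It is proved at the end of the section.

**Lemma 4.1.**

*(a) If $|x|\ge r/2$, then $G(0,x)\le C\bar G(r)$. Moreover, $\chi(2r)\le C\chi(r)$, and $\bar G(R)\le C(r/R)\bar G(r)$ for $r\le R$.*

*(b) For every $v\in\mathbb Z^d$,*
$$
G\phi_r(v)\le C\bar G(r)\min(1,r/|v|),\qquad |G\phi_r(v)-\bar G(r)|\le C\bar G(r)\,|v|/r.
$$

*(c) For every $k\ge1$ there is $M_k$ with the following property. Let $\ell\le\rho\le\rho'\le R$ and $\chi(\rho')\ge M_k\chi(\rho)$. Then $\rho'\ge2^k\rho$, and there are $s_1,\dots,s_k\in[\rho,\rho']$ such that*
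$$
\alpha=\frac1k\sum_{i=1}^k\frac{\phi_{s_i}}{\bar G(s_i)}
$$
*satisfies, with $C$ independent of $k$,*
$$
\mathcal E(\phi_\ell,\alpha,\phi_R)\le\frac Ck\,\bar G(R), \tag{4.1}
$$
$$
\sum_{v\in\Lambda_\rho}\alpha(v)G\phi_\ell(v)\le\frac Ck,\qquad \alpha(v)G\phi_\ell(v)\le\frac C{|\Lambda_\rho|}\quad\text{for }v\notin\Lambda_\rho. \tag{4.2}
$$

*Proof of Theorem 2.3.*

***Step 1. Random currents.*** Let $V$ be a finite graph. A current $\mathbf n$ assigns a nonnegative integer to each edge of $V$. Its weight is $w(\mathbf n)=\prod_e\beta^{\mathbf n_e}/\mathbf n_e!$, and its source set $\partial\mathbf n$ consists of the vertices at which the incident values have odd sum. We write $xy$ for $\{x\}\triangle\{y\}$, let $Z=\sum_{\partial\mathbf n=\emptyset}w(\mathbf n)$, and set
$$
W^{X,Y}[F]=Z^{-2}\sum_{\partial\mathbf n_1=X,\ \partial\mathbf n_2=Y}w(\mathbf n_1)w(\mathbf n_2)F(\mathbf n_1+\mathbf n_2).
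$$
Let $\mathcal C(x)$ be the set of vertices joined to $x$ by edges on which $\mathbf n_1+\mathbf n_2>0$. The current expansion gives $W^{xy,zt}[1]=G_V(x,y)G_V(z,t)$. The switching lemma [1, 13] gives
$$
W^{xv,vy}[F]=W^{xy,\emptyset}\big[F\,\mathbf 1_{v\in\mathcal C(x)}\big],\qquad K_V(x,y,z,t)=W^{xy,zt}[z\in\mathcal C(x)]. \tag{4.3}
$$

On the event $\mathcal C(x)=T$, both currents vanish on the edges leaving $T$. The sum then factorises over $T$ and $V\setminus T$. Adding a pair of sources outside $T$ to either current therefore multiplies the sum by the two-point function of that pair in $V\setminus T$. Hence
$$
A_V(x,y;z,t)=W^{xy,zt}[z\notin\mathcal C(x)]=W^{xy,\emptyset}\big[G_{V\setminus\mathcal C(x)}(z,t)\big]. \tag{4.4}
$$

We also need the bound
$$
W^{zt,\emptyset}[u,v\in\mathcal C(z)]\le G_V(z,u)G_V(u,v)G_V(v,t)+G_V(z,v)G_V(v,u)G_V(u,t), \tag{4.5}
$$
whose proof we recall from [2]. Write $D=V\setminus\mathcal C(u)$. By (4.3) and the factorisation, the left side equals
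$$
W^{zv,vt}[v\in\mathcal C(u)]=W^{\emptyset,\emptyset}\big[G_V(z,v)G_V(v,t)-G_D(z,v)G_D(v,t)\big].
$$
Since $G_D\le G_V$, the integrand is at most
$$
(G_V-G_D)(z,v)\,G_V(v,t)+G_V(z,v)\,(G_V-G_D)(v,t).
$$
By (4.4) with $x=y=u$,
$$
W^{\emptyset,\emptyset}[(G_V-G_D)(z,v)]=K_V(u,u,z,v)=G_V(z,u)G_V(u,v).
$$
The same identity holds for the pair $(v,t)$, and (4.5) follows.

***Step 2. The cutting inequality.*** We claim that, for all nonnegative finitely supported functions $f',h',f,h,\alpha$,
$$
K(f',h',f,h)\le G(f',h')\,\mathcal E(f,\alpha,h)+2K(f',h',f,\alpha Gh)+2K(f',h',\alpha Gf,h). \tag{$*$}
$$
Only finitely many correlations appear in $(*)$, so it suffices to prove it on $V=\Lambda_N$ and let $N\to\infty$. In this step we drop the subscript $V$.

Let $D\subset V$ and $z,t\in D$. Apply Step 1 on the graph $D$, with $\mathcal N=\sum_v\alpha(v)\mathbf 1_{v\in\mathcal C(z)}$. Expanding $W^{zt,\emptyset}[(1-\mathcal N)^2]\ge0$ and using (4.3) and (4.5), we find
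$$
G_D(z,t)\ge2\sum_v\alpha(v)G_D(z,v)G_D(v,t)-2\sum_{u,v}\alpha(u)\alpha(v)G_D(z,u)G_D(u,v)G_D(v,t). \tag{4.6}
$$
If $z$ or $t$ lies outside $D$, both sides vanish.

Put $\Delta_D=G-G_D\ge0$. In the last sum of (4.6) we bound $G_D$ by $G$. In the first sum we use
$$
G_D(z,v)G_D(v,t)\ge G(z,v)G(v,t)-\Delta_D(z,v)G(v,t)-G(z,v)\Delta_D(v,t).
$$
Multiplying by $f(z)h(t)$ and summing gives
$$
\Delta_D(f,h)\le\mathcal E(f,\alpha,h)+2\Delta_D(f,\alpha Gh)+2\Delta_D(\alpha Gf,h). \tag{4.7}
$$

Define a positive measure on subsets of $V$ by
$$
m(D)=\sum_{x,y}f'(x)h'(y)\,W^{xy,\emptyset}[V\setminus\mathcal C(x)=D].
$$
Its total mass is $G(f',h')$, and (4.4) says that $K(f',h',\cdot,\cdot)=\sum_Dm(D)\Delta_D(\cdot,\cdot)$. Summing (4.7) against $m$ proves $(*)$.

***Step 3. Avoidance over many scales.*** Let $k$ be a large integer, to be chosen in terms of $d$ and $J$, and take $M=M_k$. We may assume that
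$$
(r_j/r_{j-2})^{3d}\,g(3r_j)\le1/k\qquad\text{for }1\le j\le J, \tag{4.8}
$$
since otherwise (2.3) holds with $c_J\le1/k$. Put $\ell=r_0$ and $L=r_J$. The aim of this step is to prove
$$
A(\phi_\ell,\phi_L;\phi_\ell,\phi_L)\ge\tfrac12\bar G(L)^2. \tag{4.9}
$$

We first note that $g$ controls $K$ when three of its four arguments are spread out. Let $\rho\le S$, let $f_0$ be a probability mass function on $\Lambda_S$, and let $0\le f_1,f_2,f_3\le\mathbf 1_S/|\Lambda_\rho|$. For $u,u'\in\Lambda_S$, translation invariance and $K\ge0$ give
$$
K(u,\mathbf 1_S,\mathbf 1_S,\mathbf 1_S)\le K(u',\mathbf 1_{3S},\mathbf 1_{3S},\mathbf 1_{3S}).
$$
Averaging over $u'$ bounds the left side by $g(3S)\Sigma(3S)^2/|\Lambda_S|$. By (2.2) and Lemma 4.1(a), $\Sigma(3S)\le C|\Lambda_S|^2\bar G(S)$. Thus
$$
K(f_0,f_1,f_2,f_3)\le C(S/\rho)^{3d}g(3S)\,\bar G(S)^2. \tag{4.10}
$$

Now define the symmetric function
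$$
q(R,R')=\frac{K(\phi_\ell,\phi_{R'},\phi_\ell,\phi_R)}{\bar G(R)\bar G(R')},\qquad\text{and set}\qquad Q_j=\max_{R,R'\in[r_{j-1},r_j]}q(R,R').
$$
By Lemma 4.1(a), $\bar G(S)\le C\bar G(R)$ for $R\le S$. So (4.10) with $\rho=r_0$ and $S=r_1$, together with (4.8), gives $Q_1\le C/k$.

For $j\ge2$, put $(\rho,\rho',S)=(r_{j-2},r_{j-1},r_j)$, and let $R\in[\rho',S]$ and $R'\in[\rho,S]$. We apply $(*)$ with $f'=f=\phi_\ell$, $h'=\phi_{R'}$, $h=\phi_R$, and the function $\alpha$ of Lemma 4.1(c). Recall that $G\phi_R\le C\bar G(R)$ and $G(\phi_\ell,\phi_{R'})\le C\bar G(R')$. After division by $\bar G(R)\bar G(R')$, the three terms are bounded as follows.

- The first is at most $C/k$, by (4.1).
- The second is at most $C\max_iq(s_i,R')$, because $\alpha G\phi_R\le C\bar G(R)\alpha$.
- In the third, we split $\alpha G\phi_\ell$ into its parts on and off $\Lambda_\rho$. By (2.1) and (4.2), the first part contributes at most $C/k$. By (4.2), the second part is at most $C\mathbf 1_S/|\Lambda_\rho|$, so it contributes at most $C/k$ by (4.10) and (4.8).

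We have shown that
$$
q(R,R')\le\frac Ck+C\max_{s\in[\rho,\rho']}q(s,R')\qquad\text{for }R\in[\rho',S],\ R'\in[\rho,S].
$$
Applying this to each argument in turn gives $Q_j\le C/k+CQ_{j-1}$. Hence $q(L,L)\le C^J/k$.

Lemma 4.1(c) also gives $\ell\le2^{-k}L$, so $G(\phi_\ell,\phi_L)\ge(1-C2^{-k})\bar G(L)$ by Lemma 4.1(b). We fix $k$ so large that $C^J/k\le1/16$ and $C2^{-k}\le1/4$. Then (4.9) follows from the definition of $A$.

***Step 4. Moving the starting points next to each other.*** Let $\Gamma=\Lambda_{2\ell}$. We first show that
$$
G_\Gamma(u,v)\ge c\,\ell^{-2d(d-1)}\qquad\text{for }u,v\in\Lambda_\ell. \tag{4.11}
$$
By (F4) and symmetry, for each $n\ge1$ there is $a\in\Lambda_n$ with first coordinate $n$ and $G_{\Lambda_n}(0,a)\ge cn^{1-d}$. Reflect in the face containing $a$ and use (F1). The correlation between $0$ and $2ne_1$ in $\Lambda_n\cup(2ne_1+\Lambda_n)$ is then at least $cn^{2-2d}$. We can pass from $u$ to $v$ one coordinate at a time, using at most $d$ such moves with $n\le\ell$ and at most $d$ single edges. All the boxes involved lie in $\Gamma$, so (F1) gives (4.11).

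Next we show that, for $u,v\in\Lambda_\ell$ and all $x,y$,
$$
G_\Gamma(u,v)\,A(u,x;v,y)\le\beta\sum_{a,b\in\Gamma,\ a\sim b}A(b,x;a,y). \tag{4.12}
$$
Again we may work in a large finite box $V$. Let $T\subset V$ contain $u$, and put $D=V\setminus T$. Let $H$ be the graph on $V$ whose edges are those of $D$ together with those of $\Gamma$. If $v,y\in D$, then (F1) and (F4) give
$$
G_\Gamma(u,v)\,G_D(v,y)\le G_H(y,u)\le\beta\sum_{a,b\in\Gamma,\ a\sim b}\mathbf 1_{b\in T}\,G_D(a,y).
$$
If $v$ or $y$ is not in $D$, the leftmost term vanishes, so the inequality between the outer terms still holds.

Take $T=\mathcal C(u)$ and apply $W^{ux,\emptyset}$. By (4.4), the leftmost term becomes the left side of (4.12). For a term on the right, we factorise first over $\mathcal C(u)$ and then over $\mathcal C(a)$, and use (4.3) in $V\setminus\mathcal C(a)$:
$$
\begin{aligned}
W^{ux,\emptyset}\big[\mathbf 1_{b\in\mathcal C(u)}G_{V\setminus\mathcal C(u)}(a,y)\big]
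&=W^{ux,ay}\big[b\in\mathcal C(u),\ a\notin\mathcal C(u)\big]\\
&=W^{\emptyset,ay}\big[G_{V\setminus\mathcal C(a)}(u,b)\,G_{V\setminus\mathcal C(a)}(b,x)\big]\\
&\le A_V(b,x;a,y).
\end{aligned}
$$
The last line uses $G_{V\setminus\mathcal C(a)}(u,b)\le1$ and (4.4). This proves (4.12).

Average (4.12) over $u,v\in\Lambda_\ell$ and $x,y\in\Lambda_L$. Since $\Gamma$ has at most $C\ell^d$ edges, (4.9) and (4.11) provide neighbours $a,b\in\Gamma$ such that
$$
A(b,\mathbf 1_L;a,\mathbf 1_L)\ge c\,\ell^{-2d^2}\chi(L)^2.
$$
Let $e=a-b$. As $2\ell\le L$, translation invariance and $A\ge0$ give
$$
A(v,\mathbf 1_{3L};v+e,\mathbf 1_{3L})\ge c\,\ell^{-2d^2}\chi(L)^2\qquad\text{for every }v\in\Lambda_L. \tag{4.13}
$$

***Step 5. A second moment bound.*** On a large finite box $V$, let $\mathcal S_{\mathbf n}(x)$ be the cluster of $x$ in the single current $\mathbf n$. Define a finite measure on subsets of $V$ by
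$$
\mu(\cdot)=\sum_{x,y\in\Lambda_{3L}}Z^{-1}\sum_{\partial\mathbf n=xy}w(\mathbf n)\,\mathbf 1_{\mathcal S_{\mathbf n}(x)\in\,\cdot}\,.
$$
Write $\mu_1(v)$ for the mass of the sets containing $v$, and $\mu_2(u,v)$ for the mass of those containing both $u$ and $v$.

If $\mathcal S_{\mathbf n_1}(x)$ meets $\mathcal S_{\mathbf n_2}(z)$, then $z\in\mathcal C(x)$. We apply the Cauchy–Schwarz inequality under $\mu\otimes\mu$ to the number of points of $\Lambda_L$ common to the two sets. With (4.3), this gives
$$
K_V(\mathbf 1_{3L},\mathbf 1_{3L},\mathbf 1_{3L},\mathbf 1_{3L})\ge\frac{\big(\sum_{v\in\Lambda_L}\mu_1(v)^2\big)^2}{\sum_{u,v\in\Lambda_L}\mu_2(u,v)^2}. \tag{4.14}
$$
Adding an independent sourceless current only enlarges a cluster, so (4.5) gives
$$
\mu_2(u,v)\le2\,G_V\mathbf 1_{3L}(u)\,G_V(u,v)\,G_V\mathbf 1_{3L}(v)\le C\chi(L)^2G(u,v).
$$

To bound $\mu_1$ from below, let $v'=v+e$ and consider a pair of currents contributing to $A_V(v,x;v',y)$. Thus $\partial\mathbf n_1=vx$, $\partial\mathbf n_2=v'y$ and $v'\notin\mathcal C(v)$. In particular, both currents vanish on the edge $\{v,v'\}$. Exchange the two currents on $\mathcal C(v')$, and then give the first current the value $1$ on $\{v,v'\}$.

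This map is injective and multiplies the weight by $\beta$. The new currents have source sets $xy$ and $\emptyset$, and the first one still joins $x$ to $v$. Summing freely over the second current, we obtain
$$
\mu_1(v)\ge\beta\,A_V(v,\mathbf 1_{3L};v+e,\mathbf 1_{3L}).
$$

Insert the bounds on $\mu_1$ and $\mu_2$ into (4.14), let $V\uparrow\mathbb Z^d$, and use (4.13). We get
$$
K(\mathbf 1_{3L},\mathbf 1_{3L},\mathbf 1_{3L},\mathbf 1_{3L})\ge c\,\ell^{-8d^2}\,\frac{|\Lambda_L|\,\chi(L)^4}{B(2L)}.
$$
By Lemma 4.1(a),
$$
B(2L)-B(L/2)\le C\,\frac{\chi(L)^2}{|\Lambda_L|}=C\,\Theta(L)B(L). \tag{4.15}
$$
In particular, $B(2L)\le CB(L)$. Since also $\Sigma(3L)\le C|\Lambda_L|\chi(L)$, we conclude that $g(3L)\ge c\,\ell^{-8d^2}\Theta(L)$. This is (2.4), and part (i) is proved.

***Step 6. Conclusion.*** Let $d\in\{3,4\}$ and $0<\varepsilon<1$. Put $\delta=\varepsilon/(12d)$, and choose $J$ so that $\theta=(1+\delta)^{-J}$ satisfies $8d^2\theta\le\varepsilon/3$. For large $L$, let
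$$
r_j=\big\lfloor L^{(1+\delta)^{j-J}}\big\rfloor,\qquad 0\le j\le J.
$$
By Assumption 1, part (i) applies to these radii. Since $r_j/r_{j-2}\le2r_j^{2\delta}$, it shows that either $g(3r_j)\ge c'r_j^{-\varepsilon/2}$ for some $j$, or $g(3L)\ge c'L^{-\varepsilon/3}\Theta(L)$. Here $c'>0$ does not depend on $L$. Consequently, for all large $L$,
$$
\Theta(L)\ge L^{-\varepsilon/2}\quad\Longrightarrow\quad g(R)\ge R^{-\varepsilon}\ \text{ for some }R\in[L^\theta,3L]. \tag{4.16}
$$

The premise of (4.16) holds for infinitely many $L$. Otherwise (4.15) would give $(1-C2^{-n\varepsilon/2})B(2^n)\le B(2^{n-1})$ for all large $n$. Then $B$ would be bounded, contrary to (F5). Since $g\le2$ and $\varepsilon$ is arbitrary, the first assertion of (ii) follows.

Finally, suppose that $\eta$ exists. Then $\chi(L)^2/|\Lambda_L|=L^{\zeta+o(1)}$ with $\zeta=4-d-2\eta$. Summing (4.15) over dyadic radii and using (F5), we find that $\zeta\ge0$ and $B(L)\le L^{\zeta+o(1)}$. Thus $\Theta(L)=L^{-o(1)}$, and the premise of (4.16) holds for every large $L$. ∎

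*Proof of Lemma 4.1.*

(a) If $|x|\ge r/2$, then (F2) gives $G(0,x)\le G(0,y)$ for all $y$ with $|y|\le r/(2d)$. There are at least $c|\Lambda_r|$ such points, and averaging over them proves the first bound. Summing it over $\Lambda_{2r}\setminus\Lambda_r$ proves the second. The third follows from (F3) and $d\ge3$.

(b) We have $|\Lambda_r|\,G\phi_r(v)=\sum_{x\in\Lambda_r-v}G(0,x)$. The terms with $x\in\Lambda_r$ sum to at most $\chi(r)$, and each other term is at most $C\bar G(r)$. Hence $G\phi_r\le C\bar G(r)$. If $|v|\ge2r$, every term is at most $C\bar G(|v|)\le C\bar G(r)\,r/|v|$. This proves the first bound.

If $|v|\le r/2$, the symmetric difference of $\Lambda_r$ and $\Lambda_r-v$ has at most $C|v|r^{d-1}$ points, all of norm at least $r/2$. The second bound then follows from (a). If $|v|>r/2$, it follows from the first bound.

(c) Let $s_0=\rho$, and let $s_{i+1}$ be the least integer $s\ge2s_i$ such that $\chi(s)\ge2\chi(s_i)$. It exists because $\chi$ is unbounded. By minimality and (a), $\chi(s_{i+1})\le C_0\chi(s_i)$ for a constant $C_0$. With $M_k=C_0^k+1$, we obtain $2^k\rho\le s_k\le\rho'$.

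Write
$$
\alpha G\phi_\ell=\frac1k\sum_{i=1}^kp_i,\qquad p_i=\frac{\mathbf 1_{s_i}\,G\phi_\ell}{\chi(s_i)}.
$$
For any $s$, we have $\sum_{v\in\Lambda_s}G\phi_\ell(v)=|\Lambda_s|\sum_u\phi_\ell(u)G\phi_s(u)$. So (b) gives
$$
\sum_vp_i(v)=1+O(2^{-i}),\qquad \sum_{v\in\Lambda_{s_n}}p_i(v)\le C\,\frac{\chi(s_n)}{\chi(s_i)}\le C2^{n-i}\quad(0\le n\le i). \tag{4.17}
$$
The case $n=0$ proves the first bound in (4.2).

For the second bound, note that $\alpha\le1/\chi(\rho)$. It therefore suffices to check that $G\phi_\ell\le C\bar G(\rho)$ off $\Lambda_\rho$. If $\ell\le\rho/2$, this follows from (a). If $\ell>\rho/2$, then $G\phi_\ell\le C\bar G(\ell)\le C\chi(\rho)/|\Lambda_\ell|\le C\bar G(\rho)$.

It remains to estimate the three terms of $\mathcal E$. By (b), $G\phi_R=\bar G(R)\big(1+O(2^{i-k})\big)$ on $\Lambda_{s_i}$. Together with (4.17), this gives
$$
G(\phi_\ell,\phi_R)=\bar G(R)\big(1+O(1/k)\big),\qquad G(\alpha G\phi_\ell,\phi_R)=\bar G(R)\big(1+O(1/k)\big),
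$$
and
$$
G(\alpha G\phi_\ell,\alpha G\phi_R)\le\frac{\bar G(R)}{k^2}\sum_{i,j=1}^k(1+C2^{j-k})\,T_{ij},\qquad T_{ij}=\sum_vp_i(v)\,\frac{G\phi_{s_j}(v)}{\bar G(s_j)}.
$$
If $i\le j$, then (b) and (4.17) give $T_{ij}\le(1+C2^{-i})(1+C2^{i-j})$. If $i>j$, let $n=\lfloor(i+j)/2\rfloor$ and split the sum according to whether $v\in\Lambda_{s_n}$. The same estimates give
$$
T_{ij}\le C2^{n-i}+C2^{j-n}\le C2^{-(i-j)/2}.
$$
The double sum is therefore at most $k^2/2+Ck$, and
$$
\mathcal E(\phi_\ell,\alpha,\phi_R)\le\bar G(R)\Big(1-2+2\cdot\frac12+\frac Ck\Big)=\frac Ck\,\bar G(R).\qquad∎
$$

*Remark 4.2.* Steps 4 and 5 use no growth condition on $\chi$. They show unconditionally that, whenever $\ell\le cL$,
$$
K(\phi_\ell,\phi_\ell,\phi_L,\phi_L)\ge\tfrac1{16}\bar G(L)^2\qquad\text{or}\qquad g(3L)\ge c\,\ell^{-8d^2}\Theta(L).
$$
Assumption 1 serves only to replace the first alternative, which involves two very different scales, by a statement about a single scale.

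*Remark 4.3.* The error in Step 3 is additive and of order $1/k$, while the comparison (4.10) costs at least $2^{3dk}$. This is why the argument needs polynomial decay of $g$ to reach a contradiction. It leaves open whether $\limsup_R g(R)>0$ in dimension three.
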